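# Random-Edge takes exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random-Edge is the simplex pivot rule that follows a uniformly random improving edge. On a Markov decision process (MDP), it is policy iteration with one uniformly random improving switch per step. The best known lower bounds were $2^{\Omega(n^{1/4})}$ for linear programs and $2^{\Omega(\sqrt{n\log n})}$ for abstract cubes. We prove a lower bound of $2^{\Omega(n)}$ for linear programs of dimension $n$ with at most $2n$ facets and polynomial encoding length. With unrestricted encoding length, the same bound holds for MDPs with $n$ states and two actions per state, and hence for abstract cubes. These bounds are optimal up to the constant in the exponent.

## 1. Introduction

Fearnley [3], adapting a construction of Friedmann [5], showed that Howard's policy iteration can take exponentially many steps. MDPs have since become a main source of lower bounds for the simplex method. Exponential bounds are now known for Zadeh's rule [2], and for Howard's algorithm even on deterministic two-action MDPs [16].

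Randomization can avoid exponential behaviour. Random-Facet is subexponential on every linear program [11, 12], and a variant takes $2^{O(\sqrt n)}$ expected pivots in dimension $n$ with $O(n)$ facets [9]. It has remained open whether the simplest randomized rule, Random-Edge, is subexponential too. The best previous bounds are as follows.

- For linear programs with $n$ variables, Friedmann, Hansen and Zwick [6] proved a lower bound of $2^{\Omega(n^{1/4})}$, using MDPs.
- For acyclic unique sink orientations (AUSOs) of the $n$-cube, which need not come from linear programs, Matoušek and Szabó [13] proved $2^{\Omega(n^{1/3})}$. Hansen and Zwick [10] improved this to $2^{\Omega(\sqrt{n\log n})}$, and wrote that going further "seems to require radically new techniques".
- The best upper bound for AUSOs is $O(1.80^n)$, due to Hansen, Paterson and Zwick [8].

We settle the question in both settings.

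**Theorem 1.** There is a constant $c>0$ such that, for all large $n$, there is a linear program with the following properties. Its feasible region is a simple $n$-dimensional polytope with at most $2n$ facets. Its coefficients are rationals with $\mathrm{poly}(n)$ bits. From a suitable vertex, Random-Edge makes at least $2^{cn}$ pivots with probability at least $1-2^{-cn}$.

**Theorem 2.** There is a constant $c>0$ such that, for all large $n$, there is an MDP with $n$ non-terminal states and two actions per state on which Random-Edge, from a suitable policy, makes at least $2^{cn}$ switches with probability at least $1-2^{-cn}$. This holds for total reward and for discount factors sufficiently close to 1. Consequently the bound holds for linear programs over combinatorial $n$-cubes, and for AUSOs.

The numbers in Theorem 2 are rationals with $2^{O(n)}$ bits. We do not know whether polynomially many bits suffice there.

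A polytope with $2n$ facets has at most $4^n$ vertices, so the worst-case complexity in both theorems is $2^{\Theta(n)}$. In particular, Random-Edge is exponentially slower than Random-Facet on actual linear programs.

**The idea.** As in [3, 5, 6], we build a counter whose progress depends on closing cycles of very high return probability. If each of $k$ bits is protected separately against random errors for $2^k$ steps, each bit needs a large gadget. We instead protect all $k$ bits together by an error-correcting code, using $O(k)$ states in total. There are three steps.

1. Random-Edge on a Klee–Minty cube produces a signal that keeps oscillating for linear time, with exponentially small failure probability (Section 3).
2. This signal continually repairs a memory based on an expander code. The memory retains $k$ bits for time $\Theta(k)$ (Section 4).
3. Two such memories take turns. While one holds $t$, the other is loaded with $t+1$ (Sections 5 and 6).

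Alternation between two copies appears, for deterministic rules, in [4, 16]. The code is Spielman's [15].

## 2. Choice systems

A *system* has $n$ states, each with two actions. Action $a$ at state $v$ is an affine form
$$Q_{v,a}(V)=r_{v,a}+P_{v,a}\cdot V,\qquad V\in\mathbb R^n.$$
The entries of $P_{v,a}$ are its *weights*. They may be negative.

A policy $\pi$ selects one action per state. If $I-P_\pi$ is invertible, the value vector $V^\pi$ is the solution of $V_v=Q_{v,\pi(v)}(V)$. A state *prefers* an action if that action's form is strictly larger than the other's at $V^\pi$.

The associated linear program is
$$\max\sum_{v,a}r_{v,a}x_{v,a}\quad\text{subject to}\quad \sum_a x_{w,a}-\sum_{v,a}P_{v,a}(w)\,x_{v,a}=1\ \text{ for all }w,\qquad x\ge0.\tag{LP}$$

Call $\pi$ *regular* if $I-P_\pi$ is invertible and $\mathbf 1^T(I-P_\pi)^{-1}>0$. A regular policy is a nondegenerate vertex of (LP). It has one edge for each unused action $(v,a)$, with reduced cost $Q_{v,a}(V^\pi)-V^\pi_v$. If switching $v$ gives another regular policy, that policy is the other end of the edge.

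Suppose the weights of every action are nonnegative with sum at most 1, and every $P_\pi$ is transient. Sending the missing probability to a terminal state gives a total-reward MDP. In this case all policies are regular and, as is standard, the feasible region is a combinatorial cube whose vertices are the policies.

**Continuous time.** Give each state an independent Poisson clock of rate 1. When its clock rings, a state takes the action it prefers. Our analysis allows ties to be resolved arbitrarily. If they are resolved by a small generic perturbation of the objective, the sequence of switches is exactly a run of Random-Edge, as long as the policies visited are regular.

## 3. A reliable oscillator

Consider signs $x_1,\dots,x_m\in\{\pm1\}$, called *levels*, each with a clock. Put $\sigma_0=1$ and $\sigma_j=x_1\cdots x_j$. When clock $j$ rings, set $x_j:=\sigma_{j-1}$. If this changes $x_j$, we call it a *flip*. Every flip changes $\sigma_m$.

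This is Random-Edge on the Klee–Minty cube, whose expected running time was studied in [1, 7]. We need a large-deviation statement. For an integer $w\ge0$, *window* $w$ is the time interval $[w,w+1)$.

**Lemma 3.** There are constants $c_0,\eta>0$ such that, for all large $m$, some initial vector has the following property. With probability at least $1-e^{-c_0m}$, in every window $w\le c_0m$, the signal $\sigma_m$ takes each sign for total time at least $\eta$.

*Proof.* By averaging, it suffices to treat a uniformly random initial vector.

The *balance* of a $\pm1$-valued function on a window is the measure of the set where it takes its less frequent value. Let $q_j(w)$ be the balance of $\sigma_j$ on window $w$. If $x_j$ does not flip in that window, then $q_j(w)=q_{j-1}(w)$. Say that level $j$ *refreshes* window $w$ if $x_j$ flips in it and $q_j(w)\ge1/8$.

We reveal the levels in increasing order, and each level in order of time. We use the following standard fact.

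$(*)$ If events are revealed successively with conditional probabilities $p_i$, then the probability that none occurs and $\sum p_i\ge X$ is at most $e^{-X}$.

Indeed, $\mathbf 1[\text{none so far}]\exp(\sum p_i)$ is a supermartingale.

**Step 1: one level.** The following bounds hold conditionally on all levels below $j$ and on the history of all levels before time $w$.

- **(A)** The probability that $x_j$ flips in window $w$ and $q_j(w)<\zeta$ is at most $8\zeta$.
- **(B)** Level $j$ refreshes window $w+1$ with probability at least $q_{j-1}(w)/15$.

For a function $f$ on a window, let $f^r$ be $f$ negated from time $r$ on. If $f^r$ and $f^{r'}$ both have balance below $\zeta$ and the same majority sign, then $|r-r'|<2\zeta$. So the set of $r$ for which $f^r$ has balance below $\zeta$ has measure at most $4\zeta$.

For (A), suppose the last flip occurs at the $i$-th ring of clock $j$ in the window, at time $r$. Then $\sigma_j=f^r$, where $f$ is determined by the conditioning and the first $i-1$ rings. The conditional density of $r$ is at most 1. The probability is therefore at most
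$$4\zeta\sum_{i\ge1}\Pr(\text{at least }i-1\text{ rings in the window})=8\zeta.$$

For (B), require exactly one ring $r'$ in window $w$ and exactly one ring $r$ in window $w+1$. Require also that $\sigma_{j-1}^r$ has balance at least $1/8$ on window $w+1$, and that $\sigma_{j-1}(r')\ne\sigma_{j-1}(r)$. This produces a refresh and has probability at least $e^{-2}q_{j-1}(w)/2\ge q_{j-1}(w)/15$.

Using the random initial value in place of $r'$ shows also that, given the lower levels, each level refreshes window 0 with probability at least $e^{-1}/4$.

**Step 2: propagation.**

- **(C)** For every $\gamma>0$ there is $J_0$ such that, if $q_j(w)\ge1/8$, then one of the next $J_0$ levels refreshes window $w+1$ with conditional probability at least $1-\gamma$.

Fix a small $\xi>0$. By (A), for each $s\ge1$, with probability at least $1-8\xi$ we have $q_{j+i}(w)\ge\xi2^{-s}$ for all $i\le2^s$. In that case the indices $2^{s-1}<i\le2^s$ contribute at least $\xi/2$ to $\sum_iq_{j+i}(w)$.

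By Markov's inequality, this happens for at least half of $s=1,\dots,S$, except with probability $16\xi$. By (B) and $(*)$, the probability of no refresh within $2^S+1$ levels is at most $16\xi+e^{-\xi S/60}$. This proves (C).

**Step 3: blocks.** Group the windows into *blocks* $b=0,1,\dots$ of $M$ consecutive windows. Group the levels into *layers* $i=1,2,\dots$ of $J$ consecutive levels, with $J$ even. Let $\xi>0$ be a new small constant.

Call the site $(i,b)$ *good* if layer $i$ refreshes every window of block $b$, and at least half of these windows have $q_{iJ}(w)\ge\xi/J$. By convention, sites with $b<0$ are good, and sites $(0,b)$ with $b\ge0$ are not. The *predecessors* of $(i,b)$ are $(i-1,b-1)$ and $(i-1,b-2)$. A *defect* is a site that is not good but has a good predecessor.

We claim that, for any $p>0$, we can choose $\xi$, then $M$, then $J$, so that $(i,b)$ is a defect with probability at most $p$. This holds conditionally on the earlier layers and, if $b\ge2$, on the history of layer $i$ before block $b-2$.

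Let $b\ge2$ and suppose a predecessor is good. Its block has at least $M/4$ windows of the same parity with balance at least $\xi/J$. By (A) and Markov's inequality, except with probability $8\xi$, at least half of them keep balance at least $\xi/J$ through the next $J/2$ levels. The pairs $\{w,w+1\}$ for these windows are disjoint, so (B) and $(*)$ apply. Except with a further probability $e^{-\xi M/240}$, one of the windows $w+1$ is refreshed in the first half of the layer.

If $b\le1$, then instead window 0 is refreshed in the first half of the layer, with probability tending to 1 as $J\to\infty$.

In either case the refreshed window is no later than the first window of block $b$. Apply (C) at most $3M$ times, with $J\ge6MJ_0$. Except with probability $3M\gamma$, the layer refreshes every window of block $b$. Finally, by (A) and Markov's inequality, the probability that more than half of these windows fall below balance $\xi/J$ after being refreshed is at most $16\xi$. The claim follows.

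Given a set $F$ of sites, keep those in the most frequent residue class of $b$ modulo 3, and reveal them in lexicographic order. The claim gives
$$\Pr(\text{all sites of }F\text{ are defects})\le p^{|F|/3}.\tag{1}$$

**Step 4: a contour argument.** Put $H=\lfloor m/(2J)\rfloor$ and fix $0\le b<H$. Let $S$ be the set of sites $(i,b)$ with $H<i\le2H$ that are not good. Let $\mathcal C$ be the smallest set that contains $S$ and contains both predecessors of each of its members that is not a defect. No member of $\mathcal C$ is good. Hence all members have nonnegative block index and positive layer index, and $\mathcal C$ is finite.

Draw the site $(i,b')$ as the unit square centred at $(b'-2i,\ i-b')$. Its predecessors are then its east and north neighbours. The sites of $S$ lie in distinct rows.

Each edge-connected component of $\mathcal C$ contains a site of $S$. Its outer boundary is a lattice circuit whose length is at least the number of its sites in $S$. Half the edges of this circuit are east or north sides of squares of the component, and those squares are defects. Thus, if $|S|\ge H/2$, the circuits have total length $\ell\ge H/2$ and determine at least $\ell/4$ distinct defects.

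To specify the circuits, choose one site of $S$ per component, in at most $2^H$ ways. Then choose the lengths, in at most $2^\ell$ ways. Then choose the circuits, in at most $6^\ell$ ways, since at most $\ell'3^{\ell'}$ circuits of length $\ell'$ surround a given square. By (1), for a small enough constant $p$,
$$\Pr(|S|\ge H/2)\le2^H\sum_{\ell\ge H/2}(12p^{1/12})^\ell\le2^{-H}.$$
So, except with probability $H2^{-H}$, each of the first $HM$ windows contains at least $H/2$ flips.

**Step 5: from flips to time.** In such a window, each sign of $\sigma_m$ occupies at least $K=\lfloor H/5\rfloor=\Omega(m)$ complete gaps between consecutive rings of the $m$ clocks. Except with probability $e^{-\Omega(m)}$, the window has at most $3m$ rings. The gaps after the start of the window are independent exponentials of rate $m$. The probability that some $K$ of the first $3m$ gaps have total length below $\eta$ is at most $2^{3m}(m\eta)^K/K!$. This is at most $2^{-m}$ for a small enough constant $\eta$. A union bound over the windows completes the proof. ∎

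## 4. A memory of linear size

From now on, $k$ is a large power of two. We identify $t\in\{0,\dots,2^k-1\}$ with its bits $t_0,\dots,t_{k-1}$.

### 4.1 The code

Given parity checks on Boolean variables, a *stopping set* is a set of variables that meets no check in exactly one variable.

**Lemma 4** (after Spielman [15]). For some constant $\alpha>0$, there are $N=O(k)$ variables and at most $N$ parity checks, each on two or three variables, such that:

1. every $t$ extends to a solution $\mathrm{enc}(t)$ whose first $k$ coordinates are $t$, and which is computed by $O(k)$ XOR gates;
2. every nonempty stopping set has more than $\alpha k$ elements.

*Proof.* We use a standard consequence of the expansion of random bipartite graphs [14]. For some constant $\beta\in(0,1)$ and every $r$, there is a bipartite graph $G_r$ with $2r$ left vertices, $r$ right vertices and $O(r)$ edges, with this property: for every left set $S$ with $|S|\le\beta r$, at least $2|S|$ right vertices have exactly one neighbour in $S$. By adding edges, we may assume that no right vertex is isolated. The graph maps $2r$ bits to $r$ parities.

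Define a code $C_k$ on $4k$ variables recursively. The code $C_1$ consists of four equal bits. The code $C_k$ has three parts:

- $k$ message bits;
- a copy of $C_{k/2}$, whose message is the image of the first part under $G_{k/2}$;
- $k$ further bits, the image of the second part under $G_k$.

The checks are the defining equations. Their total size is $O(k)$.

Let $\alpha=\beta/2$. Let $S=S_1\cup S_2\cup S_3$ be a stopping set, split according to the three parts, with $|S|\le\alpha k$. The property of $G_k$ gives $2|S_2|\le|S_3|\le\alpha k$. Since $S_2$ is a stopping set of $C_{k/2}$, it is empty by induction. The property of $G_{k/2}$ then gives $S_1=\emptyset$. The checks defining the third part give $S_3=\emptyset$.

Finally, split each long check into checks of size three by introducing its partial sums as variables. A nonempty stopping set of the new system restricts to a nonempty stopping set of the old one. ∎

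Since $\alpha k\ge1$, every variable belongs to a check.

### 4.2 Construction of the memory

We describe the memory as a system with *costs*, in which smaller is preferred. Its actions are forms $C_{v,a}(c)=\kappa_{v,a}+A_{v,a}\cdot c$ satisfying
$$|\kappa_{v,a}|\le1,\qquad\|A_{v,a}\|_1\le1/4.\tag{2}$$
Every policy therefore has a unique cost vector $c^\pi$. The parameters $R=O(1)$ and $m=O(k)$ are fixed in Lemma 6. Put
$$\omega=\frac1{8N(2R+1)},\qquad\rho=\omega^N/5.$$

**Oscillator states.** There are states $p_1,\dots,p_m$ with actions $x_j=\pm1$, and two *signals* $\lambda^+,\lambda^-$, which are affine forms in the costs of these states. With $\sigma_j$ as in Section 3, we require that under every policy
$$p_j\text{ prefers }\sigma_{j-1},\qquad0<\lambda^{\sigma_m}\le\rho\,\lambda^{-\sigma_m}.\tag{3}$$
We give two implementations. This is the only difference between the constructions for Theorems 1 and 2.

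*Signed version (Theorem 1).* Let $\nu=k^{-2}$, $D_0=1$ and $D_j=-\nu\,c(p_j)$. Action $x$ at $p_j$ costs $-xD_{j-1}$. Then $D_j=\nu^j\sigma_j$, and $\lambda^s=(1+\rho)\nu^m-sD_m$ satisfies (3).

*Nonnegative version (Theorem 2).* Let $\rho_m=\rho$ and $\rho_{j-1}=\rho_j^2/2$. Put $\lambda_0^+=\rho_0$ and $\lambda_0^-=1$. Action $x$ at $p_j$ costs $\lambda^x_{j-1}$. Writing $\Sigma_j=\lambda^+_{j-1}+\lambda^-_{j-1}$, define
$$\lambda_j^+=c(p_j)/4,\qquad\lambda_j^-=\rho_j\Sigma_j/8.$$
By induction, $0<\lambda_j^{\sigma_j}\le\rho_j\lambda_j^{-\sigma_j}$. Indeed, if $\sigma_j=+1$ then $c(p_j)\le\rho_{j-1}\Sigma_j$, and if $\sigma_j=-1$ then $c(p_j)\ge\Sigma_j/2$. So $\lambda^\pm=\lambda^\pm_m$ satisfies (3).

**Literal states.** A *literal* $\ell=(i,b)$ assigns the value $b$ to code variable $i$. It has one *check state* for each check containing $i$. It also has $2R$ *guards*, $R$ of each type $s\in\{+,-\}$. Define two linear forms:

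- $z_\ell$ is the average cost of the check states of $\ell$;
- $y_\ell$ is the average of $2R+1$ terms, namely $z_\ell$ and the costs of the guards of $\ell$.

The actions of a check state of $\ell$ are the assignments to the other variables of the check that, together with $\ell$, satisfy it. For a check of size two, the single assignment is listed twice. An assignment costs $\frac18\sum y_{\ell'}$, summed over its literals $\ell'$.

A guard of $\ell$ of type $s$ is either *closed*, with cost $z_\ell/4$, or *open*, with cost $\lambda^s$.

The memory has $O(k)$ states and satisfies (2).

### 4.3 Storage

Given $t$, call a literal *true* if it agrees with $\mathrm{enc}(t)$, and *false* otherwise. A policy *stores* $t$ if:

- **(S1)** every true literal has all its guards closed, and its check states choose only true literals;
- **(S2)** for each type $s$, at most $\alpha k$ false literals have no open guard of type $s$.

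**Lemma 5.** Suppose the policy stores $t$. Then $z_\ell=0$ for true literals and $z_\ell>0$ for false literals. Every switch that would violate (S1) is strictly worse. Every guard of type $\sigma_m$ of a false literal prefers to be open.

*Proof.* The signals are positive, so all literal states have nonnegative cost. By (S1), the costs of the states of true literals satisfy a closed homogeneous system of equations, so they are zero.

Every check state of a false literal $\ell$ chooses some false literal $\ell'$. Draw an arrow $\ell\to\ell'$ for each such choice. Along an arrow, $z_\ell\ge\omega z_{\ell'}$, and $z_\ell\ge\omega\,c(g)$ for every guard $g$ of $\ell'$.

Consider the false literals reachable from $\ell$ in one or more steps. Their variables form a nonempty stopping set. By Lemma 4 and (S2), one of these literals has an open guard of type $-\sigma_m$. It is reachable in at most $N$ steps, so
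$$z_\ell\ge\omega^N\lambda^{-\sigma_m}\ge5\lambda^{\sigma_m}>0.$$
This proves both claims about false literals. A switch violating (S1) would replace an action of cost zero by one of positive cost. ∎

Define the policy $\pi_t$ as follows. The oscillator has the initial vector from Lemma 3. Guards of true literals are closed, and guards of false literals are open. For a check of size three, each check state gives the first of its other two variables that variable's value in $\mathrm{enc}(t)$. For a check of size two, it takes its first action.

Then $\pi_t$ stores $t$. Moreover, each coordinate of $\pi_t$ is a constant, a bit of $\mathrm{enc}(t)$, or the negation of such a bit.

**Lemma 6.** Given $T=O(k)$, we can choose $R=O(1)$ and $m=O(k)$ so that the following holds for every $t$. Outside an event of probability at most $8^{-k}$, determined by the clocks alone, the memory started at $\pi_t$ stores $t$ throughout $[0,T]$, however ties are resolved.

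*Proof.* By (3), the oscillator runs the process of Section 3. Choose $m$ so that Lemma 3 covers $[0,T+1]$ with failure probability at most $16^{-k}$. Condition on oscillator clocks for which its conclusion holds.

Call a guard of type $s$ *safe* in window $w$ if its clock does not ring in that window, and its last earlier ring, if there is one, occurred while $\sigma_m=s$. For fixed $w$, these events are independent over the guards. Each has probability at least $\eta e^{-2}$.

For fixed $w$ and $s$, the probability that more than $\alpha k$ false literals have no safe guard of type $s$ is at most
$$2^N(1-\eta e^{-2})^{R\alpha k}.$$
This is at most $16^{-k}$ for a large enough constant $R$. Exclude these events for all $w\le T$ and both types. The total excluded probability is at most $8^{-k}$.

Now use induction over the rings. As long as the policy has stored $t$, Lemma 5 shows that the next ring preserves (S1). It also shows that each guard of a false literal is open in any window in which it is safe. So (S2) is preserved too. ∎

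## 5. The counter

We return to maximizing values, and use a state's name also for its value variable.

### 5.1 The calculator

**Lemma 7.** There is an acyclic system with an input variable $u$ and $m_0=O(k)$ states, where $m_0$ does not depend on $R$ or $m$. It comes with affine forms $Z$ and $Z_{v,a}$, one for each memory action $(v,a)$, and a number $\varepsilon\in(0,0.01)$, such that:

1. all its actions, and the forms $Z$ and $Z_{v,a}$, have nonnegative weights with sum less than 1;
2. for every policy and every $u\in[0,2^k]$, the forms $Z$ and $Z_{v,a}$ are within $0.01$ of $u$;
3. if $u=t\in\{0,\dots,2^k-2\}$ and every state uses a maximizing action, then $Z_{v,a}=Z+2\varepsilon$ for $a=\pi_{t+1}(v)$, and $Z_{v,a}=Z-2\varepsilon$ otherwise.

All its numbers have $\mathrm{poly}(k)$ bits.

*Proof.* Consider programs $Y_0=u$, $Y_j=\max(0,f_j(Y_0,\dots,Y_{j-1}))$, with each $f_j$ affine. The top bit of an integer $0\le u<2^k$ is
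$$\max(0,u-2^{k-1}+1)-\max(0,u-2^{k-1}).$$
Subtracting its contribution and repeating extracts all the bits. Negation is affine, and $a\wedge b=\max(0,a+b-1)$. So a program of length $m_0=O(k)$ computes $\mathrm{enc}(u+1)$. For each $(v,a)$ there is then an affine form $f_{v,a}(Y)$ that equals $+1$ if $a=\pi_{u+1}(v)$, and $-1$ otherwise.

To remove negative weights, change variables successively to $U_0=u$ and $U_j=Y_j+F_j(U_0,\dots,U_{j-1})$. Here $F_j$ is a linear form with positive weights, large enough that $F_j+f_j$ has nonnegative weights when written in the variables $U$. Then
$$U_j=\max(F_j,\ F_j+f_j),$$
and these two forms are the actions of state $j$.

The coefficients can be taken to be integers that grow by a factor $2^{O(k)}$ per step. Rescaling $U_j$ by $K^{-j}$, for a suitable $K=2^{\mathrm{poly}(k)}$, makes every weight sum at most $1/2$.

Choose a linear form $F$ with positive weights such that every $F+2f_{v,a}$ has nonnegative weights. Put
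$$Z=(1-2^{-k}/200)\,u+\varepsilon F,\qquad Z_{v,a}=Z+2\varepsilon f_{v,a}.$$
For $u\in[0,2^k]$, the values under all policies are bounded by $2^{\mathrm{poly}(k)}$. Hence a sufficiently small $\varepsilon=2^{-\mathrm{poly}(k)}$ gives all three properties. ∎

### 5.2 Registers

Put $L=200(k+m_0)$, and fix the memory by Lemma 6 with $T=63L$.

Consider the forms $z_\ell$ and the cost differences between the two actions of a memory state. Let $\Gamma\in(0,1]$ be a lower bound on their nonzero absolute values over all memory policies. Set
$$\mu=\frac{\varepsilon}{100},\qquad\delta=\frac{\mu\Gamma}{100k2^k},\qquad\theta=\frac{\delta}{800L}.$$

The full system consists of two identical *registers*. Each has a distinguished state called its *hub*. Within a register, $h$ denotes its own hub and $u$ denotes the other register's hub. A register contains a calculator with input $u$, a copy of the memory, and the following states.

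| States | First action | Second action |
|---|---|---|
| delay states $d_1,\dots,d_{2L}$ | off: $h$ | on: $d_{i-1}-\theta$ |
| a gate $g_{v,a}$ for each memory action | off: $h$ | on: $\frac12(Z_{v,a}+T_1)-\frac34$ |
| selector $e$ | low: $B$ | high: $\frac12(Z+T_2)-\frac34+\varepsilon+\theta$ |
| readers $r_0,\dots,r_{k-1}$ | off: $h$ | on: $O_i+2k\delta2^i$ |
| barrier states $b_1,\dots,b_{8L}$ | exit: $e$ | pass: $b_{i-1}-\theta$ |

The hub is $h=b_{8L}$. The other symbols abbreviate affine forms:
$$d_0=u,\qquad T_1=d_L+L\theta,\qquad T_2=d_{2L}+2L\theta,\qquad B=\tfrac12(Z+u)-\tfrac34,$$
$$b_0=\left(\tfrac12-\delta\right)h+\frac1{2k}\sum_ir_i+8L\theta.$$
The form $O_i$ is the average value of the check states of the literal "$t_i=1$".

Let $V$ be the vector of values of the memory states. In the register, memory action $(v,a)$ has the form
$$h-\mu\kappa_{v,a}+A_{v,a}\cdot(V-h\mathbf 1)+\tfrac12(g_{v,a}-h).\tag{4}$$

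The system has $n=O(k)$ states. Informally, the gates load the memory, the readers convert its contents into the value of the hub, and the barrier keeps the hub disconnected from the readers during loading.

Call a memory *free* if all its gates have values within $\theta$ of $h$.

**Lemma 8.** The following hold at any policy whose values are defined.

- **(a)** In a free memory, every preference of the stand-alone memory of Section 4 is still a preference. If the memory also stores $t$, then reader $i$ prefers on when $t_i=1$, and off when $t_i=0$.
- **(b)** If $g_{v,a}=h+\varepsilon$ whenever $a=\pi_t(v)$, and all other gates have value $h$, then every memory state $v$ prefers $\pi_t(v)$.

*Proof.* Let $\pi$ be the current memory policy. By (2) and (4),
$$\|V-h\mathbf 1+\mu c^\pi\|_\infty\le\tfrac23\max|g_{v,a}-h|.\tag{5}$$

In a free memory, (4) is therefore within $\theta$ of $h-\mu C_{v,a}(c^\pi)$. Since $2\theta<\mu\Gamma$, preferences are preserved. If the memory stores $t$, Lemma 5 shows that the on action of reader $i$ is at least $h-\theta+2\delta>h$ when $t_i=1$. It is at most $h-\mu\Gamma+\theta+k\delta2^k<h$ when $t_i=0$.

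In (b), we have $\|V-h\mathbf 1\|_\infty\le\frac43(\mu+\varepsilon/2)$. So $\pi_t(v)$ beats the other action by at least
$$\varepsilon/2-2\mu-\tfrac23(\mu+\varepsilon/2)>0.\qquad∎$$

A register is *set to* $t$ if its memory stores $t$, all its gates are off, and reader $i$ is on exactly when $t_i=1$. By (5) and Lemma 5, we then have $O_i=h$ whenever $t_i=1$. Hence
$$b_0=h+\delta(t-h)+8L\theta,\qquad\text{where }8L\theta=\delta/100.\tag{6}$$
The register *holds* $t$ if, in addition, all its barrier states pass. Then $h=b_0-8L\theta$, and (6) gives $h=t$.

### 5.3 Feasibility

Call a policy *sound* if each register either holds a number or has a barrier state that exits.

**Lemma 9.** The nonnegative version is an MDP in which every policy terminates. In the signed version, the feasible region of (LP) is bounded and every sound policy is regular.

*Proof.* Every action has weight sum at most 1. Call an action *leaky* if the sum is less than 1. Negative weights occur only on oscillator states, and only in the signed version.

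Under any policy, every state has a path to a leaky action that follows positive weights and enters no oscillator state. To see this, note the following.

- Calculator actions, selector actions, on actions of gates, and the pass action of $b_1$ are leaky.
- Barrier states, including the hubs, lead to $b_1$ or to the selector.
- Memory actions put weight at least $1/4$ on the hub.
- Delay states, readers and off gates lead to a hub or to a check state.

This proves the claim about the nonnegative version.

Now take the signed version. Suppose $x\ge0$ is a nonzero solution of the homogeneous equations of (LP). Summing the equations shows that $x$ vanishes on leaky actions. Choose a policy that uses an action with positive $x$ wherever one exists, and follow the path above from such a state. The equation of each successive state forces it to have an action with positive $x$. We reach a leaky action with positive $x$, a contradiction. So the region is bounded.

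Let $\pi$ be sound. Call its oscillator states and open guards *special*. Write $P_\pi=P^++\Delta$, where $\Delta$ consists of the terms $\pm\nu(V_{p_j}-h)$ in (4). Only special rows of $\Delta$ can be nonzero, and each has $\ell_1$-norm at most $2\nu$. The matrix $P^+$ is substochastic, and it is transient by the same paths. Put $G=(I-P^+)^{-1}$, so $G\ge I$ entrywise.

The Markov chain $P^+$ cannot reach a special state from a hub. If the hub's barrier has an exit, the chain visits only barrier, selector, calculator and delay states before its next hub. If the register holds a number, the chain visits only barrier states, readers, states of true literals and off gates before its next hub.

From a gate, the chain also meets no special state before a hub. From a memory state, it moves to a gate or a hub with probability at least $3/4$. Therefore, from any start, the expected number of visits to special states is at most $4/3$. Every row of $G\Delta$ thus has $\ell_1$-norm at most $3\nu$.

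It follows that $I-P_\pi=(I-P^+)(I-G\Delta)$ is invertible. The row vector $y=\mathbf 1^T(I-G\Delta)^{-1}$ satisfies
$$\|y-\mathbf 1^T\|_1\le\frac{3n\nu}{1-3\nu}<1,$$
because $n=O(k)$ and $\nu=k^{-2}$. So $y>0$, and $\mathbf 1^T(I-P_\pi)^{-1}=yG>0$. ∎

## 6. The run

*Phase $t$* begins with one register, the *leader*, holding $t$. The other register, the *follower*, holds $t-1$ and has all its delay states off. We start in phase 1, with the two memories at $\pi_1$ and $\pi_0$.

**Proposition 10.** With probability at least $1-2^{-k}$, the process completes phases $1,\dots,2^k-2$ and visits only sound policies while doing so.

*Proof.* A *round* lasts until every clock has rung. A *sweep* of a list of states lasts until their clocks have rung in the listed order. A sweep of $j$ states is a sum of $j$ unit exponentials, so it takes time in $[j/2,2j]$ except with probability $2e^{-j/6}$.

Each phase uses a bounded number of assumptions of the following kinds:

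- a round takes at most $L/8$;
- a sweep of the calculator, in topological order, takes at most $L/4$;
- a sweep of either half of the delay states takes between $L/2$ and $2L$;
- a sweep of the barrier takes between $4L$ and $16L$;
- a memory that starts free at some $\pi_{t'}$ stores $t'$ for time $63L$, provided it remains free.

The last assumption is justified by Lemmas 6 and 8(a). Each assumption concerns the clocks after a stopping time, and fails with probability at most $8^{-k}$. The probability of any failure in $2^k$ phases is $O(4^{-k})\le2^{-k}$. Assume that none fails.

We show that phase $t$ leads to phase $t+1$, with the roles exchanged, within time $21L$. The assertions below are proved together by induction over the rings. They include that the policy is sound and that, until the last switch of the phase,
$$\text{the leader holds }t,\quad\text{and the follower's hub has value in }[t-1,\ t-0.7].\tag{7}$$

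**The leader.** Here $h=t$ and $u\le t-0.7$. All delay states have value at most $h$, so they prefer off. They are all off after one round.

By Lemma 7(2), the on actions of the gates and both actions of the selector have value less than $h$. So the gates stay off. The barrier states have values at least $h$, so they keep passing. The memory remains free and stores $t$, and the readers do not switch. Thus the leader continues to hold $t$.

**The follower's delay states.** From here on, all symbols refer to the follower, so $u=t$.

Suppose the delay states that are on form an initial segment. By (7), these states and the next one prefer on, and all later ones prefer off. The delay states therefore turn on in one sweep. Let $\tau_1$ be the time at which $d_L$ turns on.

Before $\tau_1$ we have $T_1=h+L\theta$. Since $t\le h+1$, the on action of each gate then has value less than $h$, and the gates stay off. From $\tau_1$ on, $T_1=t$.

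Similarly, the selector prefers low until $d_{2L}$ turns on. After that it prefers high, which then has value $B+\varepsilon+\theta$. Let $\tau_2$ be its first ring after $d_{2L}$ turns on. Then
$$\tau_1+L/2\le\tau_2\le\tau_1+2L+L/8.$$
Throughout the phase, $|B-(t-\frac34)|\le0.005$.

**Stage 1: opening the barrier (before $\tau_1$).** The follower stays set to $t-1$. If the selector is initially high, its value is less than $h=t-1$, and no barrier state switches before the selector's first ring.

Once the selector is low, we have $e=B$, and every barrier state prefers exit. To see this, consider two cases.

- If no barrier state exits, every pass action has value at most $t-1+\delta/100<B$.
- If some barrier state exits, then $B-\delta/100\le h\le B$. By (6), $b_0\le B-\delta/5+\delta/100<B$. So all $b_i\le B$, and every pass action has value less than $B$.

After two rounds, all barrier states exit and $h=B$. After one sweep of the calculator, all its states use maximizing actions, and they continue to do so while $u=t$. Both events occur within time $L/4$ of the start of the phase, hence before $\tau_1$.

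A barrier state prefers exit whenever a barrier state of smaller index exits. So after $\tau_1$, the hub can switch to pass only when all other barrier states pass, and only after a full sweep of the barrier. This cannot happen before $\tau_1+4L$. Until it happens, $h=e$.

**Stage 2: loading (from $\tau_1$ to $\tau_2$).** Now $h=B$. By Lemma 7(3), the on action of $g_{v,a}$ has value $h+\varepsilon$ if $a=\pi_{t+1}(v)$, and $h-\varepsilon$ otherwise.

After one round, exactly the gates of the first kind are on. By Lemma 8(b), after a second round the memory policy is $\pi_{t+1}$. It stays there until $\tau_2$.

**Stage 3: releasing and closing (after $\tau_2$).** The selector's switch raises $h$ to $B+\varepsilon+\theta$. Gates that are on now have value $h-\theta$, and all gates prefer off. So the memory becomes free at time $\tau_2$, with policy exactly $\pi_{t+1}$.

By Lemma 8(a), one round later the register is set to $t+1$. This happens by time $\tau_1+2L+L/4$, when the hub still exits. Now (6) gives
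$$b_0-8L\theta=h+\delta(t+1-h)>h=e.$$
So each barrier state prefers pass once all barrier states of smaller index pass. Within one further sweep the hub passes, and at that moment the register holds $t+1$. The old leader holds $t$ and has all its delay states off. Phase $t+1$ begins.

The values of $h$ found in the three stages verify (7). At all times the follower either holds a number or has an exiting barrier state, so the policy is sound.

The phase lasts at most $2L+(2L+L/4)+16L<21L$. A released memory is needed only for the rest of its phase, the next phase, and Stage 1 of the phase after that. This takes less than $63L$, and the memory is free throughout. The induction is complete. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** Use the signed version. The numbers $\rho$ and $\nu^m$ have $\mathrm{poly}(k)$ bits. By Cramer's rule we can take $\Gamma=2^{-\mathrm{poly}(k)}$. Hence all coefficients of (LP) have $\mathrm{poly}(k)$ bits.

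The program has $2n$ nonnegative variables and $n$ equations. By Lemma 9, its feasible region is bounded and has a nondegenerate vertex. It is therefore an $n$-dimensional polytope with at most $2n$ facets.

Apply the standard perturbation by $(\zeta,\zeta^2,\dots)$ to the right-hand side and to the objective. For a sufficiently small $\zeta=2^{-\mathrm{poly}(k)}$, this preserves the signs of all nonzero basic variables and reduced costs, makes the polytope simple, and removes all ties.

Sound policies remain vertices, so the process in Proposition 10 is a run of Random-Edge. Each phase contains a pivot. There are thus at least $2^k-2$ pivots with probability at least $1-2^{-k}$, and $n=O(k)$.

For an arbitrary large dimension, take the largest power of two $k$ whose construction fits. Pad with isolated states that have two constant actions and start at the better one. ∎

**Proof of Theorem 2.** Use the nonnegative version, which is a total-reward MDP by Lemma 9. Perturb the rewards to remove ties, pad as above, and apply Proposition 10.

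There are finitely many policies, all of them terminate, and there are no ties. Every discount factor sufficiently close to 1 therefore gives the same preferences at every policy. Finally, the feasible region of (LP) is a combinatorial cube, and the objective orients its edges as an AUSO. ∎

## References

1. J. Balogh and R. Pemantle. The Klee–Minty random edge chain moves with linear speed. *Random Structures & Algorithms*, 2007.
2. Y. Disser, O. Friedmann and A. V. Hopp. An exponential lower bound for Zadeh's pivot rule. *Mathematical Programming*, 2023.
3. J. Fearnley. Exponential lower bounds for policy iteration. ICALP 2010.
4. J. Fearnley and R. Savani. The complexity of the simplex method. STOC 2015.
5. O. Friedmann. An exponential lower bound for the parity game strategy improvement algorithm as we know it. LICS 2009.
6. O. Friedmann, T. D. Hansen and U. Zwick. Subexponential lower bounds for randomized pivoting rules for the simplex algorithm. STOC 2011.
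7. B. Gärtner, M. Henk and G. M. Ziegler. Randomized simplex algorithms on Klee–Minty cubes. *Combinatorica*, 1998.
8. T. D. Hansen, M. Paterson and U. Zwick. Improved upper bounds for Random-Edge and Random-Jump on abstract cubes. SODA 2014.
9. T. D. Hansen and U. Zwick. An improved version of the Random-Facet pivoting rule for the simplex algorithm. STOC 2015.
10. T. D. Hansen and U. Zwick. Random-Edge is slower than Random-Facet on abstract cubes. ICALP 2016.
11. G. Kalai. A subexponential randomized simplex algorithm. STOC 1992.
12. J. Matoušek, M. Sharir and E. Welzl. A subexponential bound for linear programming. *Algorithmica*, 1996.
13. J. Matoušek and T. Szabó. Random Edge can be exponential on abstract cubes. *Advances in Mathematics*, 2006.
14. M. Sipser and D. A. Spielman. Expander codes. *IEEE Transactions on Information Theory*, 1996.
15. D. A. Spielman. Linear-time encodable and decodable error-correcting codes. *IEEE Transactions on Information Theory*, 1996.
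16. H. Zhong and Y. Ye. Policy iteration is not polynomial for deterministic Markov decision processes: the price of algorithmic anarchy. arXiv:2609.40147, 2026.
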